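\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amssymb,amsthm,mathtools,tikz-cd,fullpage,enumitem,hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\SL}{\operatorname{SL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{question}[theorem]{Question}
\setlist[enumerate]{label={\rm(\roman*)}}

\title{Dominant maps between del Pezzo surfaces of degree one from chains of Halphen pencils}
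\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use chains of Halphen pencils to show that, over a pseudo algebraically closed field of characteristic zero, two del Pezzo surfaces of degree one with the same Galois action on their Picard lattices dominate each other. We deduce the same for surfaces with good reduction over $p$-adic fields, for large $p$. Unirationality of such surfaces therefore depends only on the class of Frobenius in $W(E_8)$. We prove that it holds for $103$ of the $112$ classes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The birational geometry of a del Pezzo surface over a non-closed field becomes more rigid as the degree drops. A surface of degree at least three with a rational point is unirational, by work of Segre, Manin and Koll\'ar \cite{Man,Kol}. In degree two it suffices to have a rational point outside a proper closed subset \cite{STV}. In degree one there is always a rational point, and the following question is a long-standing one.

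\begin{question}\label{q:unirational}
Is every del Pezzo surface of degree one unirational over its ground field?
\end{question}

Koll\'ar--Mella \cite{KM} answered it for surfaces of Picard rank greater than one, in characteristic different from $2$. In Picard rank one, much of the literature concerns the weaker property of Zariski density of rational points, see \cite{SvL,DW}. Unirational examples of Picard rank one were found recently by Cheltsov--Loginov--Orlov--Prokhorov \cite{CLOP}, over $\QQ$, $\FF_5$ and $\mathbb{C}(t)$. They also showed that all real del Pezzo surfaces of degree one are unirational. Massarenti \cite{Mas} applies their construction to threefolds.

One difficulty is that these surfaces have eight moduli, and in Picard rank one two of them are birational only if they are isomorphic \cite{Man}. Birational maps thus carry no information from one surface to another. The only discrete invariant at hand is the \emph{type}, that is, the conjugacy class of the Galois action $\Gal(\bar k/k)\to W(E_8)$ on the geometric Picard lattice.

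In this paper we show that the moduli disappear when birational maps are replaced by dominant ones, provided that varieties over the ground field have enough points. Recall that $k$ is \emph{pseudo algebraically closed} (PAC) if every geometrically integral $k$-variety has a $k$-point.

Here is the basic step. Let $\tau$ be a point of prime order $\ell$ on a smooth anticanonical curve of $S'$. The blow-up $X$ of $S'$ at $\tau$ carries a second pencil of curves of genus one, a Halphen pencil of index $\ell$. It is a twist of its Jacobian fibration $J$, and $J$ is the anticanonical fibration of another del Pezzo surface $S$ of the same type:
\[
\begin{tikzcd}
S' \arrow[d,dashed] & X \arrow[l] \arrow[rr,dashed,"\ell^2:1"] \arrow[dr] & & J \arrow[r] \arrow[dl] & S.\\
\PP^1 & & \PP^1 & &
\end{tikzcd}
\]
Halphen pencils and their Jacobians are classical, see \cite{CD}. The second fibration attached to a torsion point was used to produce rational points by Bulthuis \cite{Bul}, and the idea of dominating a surface of degree one by another del Pezzo surface is the basis of \cite{CLOP}. Our contribution concerns the iteration of this step. Each step has one free parameter. We show that, for suitable primes, the chains of length eight starting at a fixed non-isotrivial surface dominate the moduli space, and that a ninth step makes the general fibre geometrically irreducible.

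\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:A}
Let $k$ be a PAC field of characteristic zero, and let $S$ and $S'$ be del Pezzo surfaces of degree one over $k$ of the same type. Then there is a dominant rational map $S'\dashrightarrow S$ over $k$.
\end{theorem}

Over a finite field, or over a local field in the case of good reduction, the type is the conjugacy class of a Frobenius element $w\in W(E_8)$.

\begin{theorem}[Theorem~\ref{thm:local}]\label{thm:B}
There are constants $p_0$ and $d$ with the following property. Let $K$ be a finite field of characteristic $p\geq p_0$, or a non-archimedean local field of residue characteristic $p\geq p_0$. Let $S$ and $S'$ be del Pezzo surfaces of degree one over $K$ of the same type, with good reduction in the local case. Then there is a separable dominant rational map $S'\dashrightarrow S$ over $K$ of degree at most $d$.
\end{theorem}

For Question~\ref{q:unirational} over $p$-adic fields we obtain the following.

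\begin{theorem}[Theorem~\ref{thm:unirational}]\label{thm:C}
Let $K$ be a finite extension of $\QQ_p$ and let $w\in W(E_8)$. Consider the del Pezzo surfaces of degree one over $K$ with good reduction and of type $w$.
\begin{enumerate}
\item If $\det(1-w)\neq 1$, all of them are unirational over $K$.
\item If $\det(1-w)=1$ and $p\geq p_0$, then either all of them are unirational over $K$ or none is.
\end{enumerate}
\end{theorem}

By Carter's tables \cite{Car}, case (i) covers $103$ of the $112$ conjugacy classes, including $21$ of the $30$ classes of Picard rank one. The other nine have characteristic polynomials
\[
\Phi_{30},\quad \Phi_{24},\quad \Phi_{20},\quad \Phi_{15},\quad \Phi_{18}\Phi_6,\quad \Phi_{12}^2,\quad \Phi_{12}\Phi_6^2,\quad \Phi_{10}^2,\quad \Phi_6^4 .
\]
We do not decide which alternative holds in (ii), so our results fall short of a full answer to Question~\ref{q:unirational}, even for good reduction. Over a given $K$ with $p\geq p_0$, they reduce that case to nine surfaces, one chosen at will in each of these classes.

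\begin{question}
Is there a unirational del Pezzo surface of degree one in characteristic zero whose Galois group is generated by a Coxeter element?
\end{question}

\subsection{Outline of the paper}
Section~\ref{sec:background} recalls the moduli and periods of marked surfaces. In Section~\ref{sec:halphen} we compute the effect of the basic step on periods. Section~\ref{sec:fibres} studies the curves that parametrize the steps out of and into a given surface. The spaces of chains are constructed in Section~\ref{sec:main}, where Theorem~\ref{thm:A} is proved. Section~\ref{sec:applications} contains the applications. Until then, all fields have characteristic zero.

\section{Background}\label{sec:background}

\subsection{Marked surfaces}
Let $I^{1,8}$ be the odd unimodular lattice with its standard basis $e_0,\dots,e_8$. Put $\kappa=-3e_0+e_1+\dots+e_8$ and $L=\kappa^\perp$. Then $I^{1,8}=\ZZ\kappa\oplus L$, and $L$ is the negative definite lattice $E_8$. Its \emph{roots} are the $240$ vectors of square $-2$, and its isometry group is $W=W(E_8)$.

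Let $S$ be a del Pezzo surface of degree one over an algebraically closed field $\Omega$. We use the following standard facts, see \cite{Man,SS}. The pencil $|-K_S|$ has a single base point $o$, and all its members are integral. Blowing up $o$ gives a rational elliptic surface with a zero section. Restriction to the generic fibre identifies $K_S^\perp$ with the Mordell--Weil group, which is therefore torsion-free. The roots correspond exactly to the sections disjoint from the zero section. Conversely, contracting the zero section of a rational elliptic surface with irreducible fibres gives a del Pezzo surface of degree one.

A \emph{marking} of $S$ is an isometry $L\simeq K_S^\perp$. It is the same as a presentation of $S$ as a blow-up of $\PP^2$ at eight ordered points. Marked surfaces have no non-trivial automorphisms. Their fine moduli space is
\[
M=U/\mathrm{PGL}_3,
\]
where $U\subset(\PP^2)^8$ is the open set of points in general position. It is a smooth geometrically integral quasi-projective $\QQ$-variety of dimension $8$, with an action of $W$.

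We call $S$ \emph{isotrivial} if the $j$-invariant is constant on its smooth anticanonical curves. This constant is then $0$. Otherwise the generic fibre would be a quadratic or quartic twist of a constant curve, and would have a rational point of order $2$. The non-isotrivial surfaces thus form the dense open set $M'\subset M$ of surfaces having a smooth anticanonical curve with $j\neq0$.

\subsection{Periods}
Let $P$ be the space of pairs $(S,E)$, with $S$ a marked surface and $E\in|-K_S|$ smooth. It is open in a $\PP^1$-bundle over $M$, and the projection $\pi\colon P\to M$ is surjective. We take $o$ as the origin of $E$. Restriction of line bundles defines the \emph{period}
\[
\chi\colon L\to\Pic^0(E)=E .
\]
Call a homomorphism $L\to E$ \emph{non-degenerate} if it vanishes on no root. The next lemma is the well-known Torelli theorem for these pairs.

\begin{lemma}\label{lem:torelli}
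The map $(S,E)\mapsto(E,\chi)$ identifies $P$ with the moduli space of elliptic curves $E$ equipped with a non-degenerate homomorphism $\chi\colon L\to E$.
\end{lemma}

\begin{proof}
Periods are non-degenerate because the sections given by roots miss the zero section. Conversely, extend $\chi$ to $I^{1,8}\to\Pic(E)$ by sending $-\kappa$ to $\cO_E(o)$. The image of $e_0$ embeds $E$ as a plane cubic, and the images of $e_1,\dots,e_8$ are distinct points on it. On the blow-up at these points, $-K$ is represented by $E$ and has square $1$. A curve of anticanonical degree zero would be a $(-2)$-curve disjoint from $E$, hence a root in $\ker\chi$. So $-K$ is ample. The two constructions work in families and are mutually inverse.
\end{proof}

Any eight distinct points on a smooth plane cubic $C$ define a homomorphism $L\to\Pic^0(C)$ by the same restriction. It may be degenerate.

\subsection{Twisted moduli spaces}
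Let $R$ be a field or a henselian valuation ring containing $\QQ$, and let $\rho\colon\pi_1(\Spec R)\to W$ be a continuous homomorphism. If $V$ is a quasi-projective $\QQ$-variety with a $W$-action, we write $V_\rho$ for the twist of $V_R$ by $\rho$. Since $M$ is a fine moduli space, \'etale descent shows that $M_\rho(R)$ classifies del Pezzo surfaces of degree one over $R$, together with an isometry between the local system $K_S^\perp$ and the twist of $L$ by $\rho$. In particular, two surfaces of the same type give two points of one twist $M_\rho$.

Over a PAC field, every non-empty open subset of a geometrically integral variety has a rational point. We use this without further comment.

\section{Jacobians of Halphen pencils}\label{sec:halphen}

\begin{definition}
For a prime $\ell$, let $Z_\ell$ be the space of triples $(E',\chi',\tau)$, where $(E',\chi')\in P$, the point $\tau\in E'$ has order $\ell$, and $\chi'(\alpha)\notin\langle\tau\rangle$ for every root $\alpha$. Write $\varphi\colon E'\to E'/\langle\tau\rangle$ for the quotient map. We define $W$-equivariant morphisms $\tilde s,\tilde r\colon Z_\ell\to P$ by
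\[
\tilde s(E',\chi',\tau)=(E',\chi'),\qquad \tilde r(E',\chi',\tau)=(E'/\langle\tau\rangle,\varphi\circ\chi'),
\]
and we put $s=\pi\circ\tilde s$ and $r=\pi\circ\tilde r$.
\end{definition}

The map $\tilde s$ is \'etale. To describe $\tilde r$, fix $(E,\chi)$. An isogeny $\varphi\colon E'\to E$ of degree $\ell$ with a generator $\tau$ of its kernel is the same as a non-zero homomorphism $\lambda\colon E[\ell]\to\ZZ/\ell$. Here $E'=E/\ker\lambda$, the map $\varphi$ is induced by multiplication by $\ell$, and $\tau$ is the image of $\lambda^{-1}(1)$. Hence
\begin{equation}\label{eq:fibre}
\tilde r^{-1}(E,\chi)=\{(\lambda,\chi') : \lambda\neq0,\ \varphi\circ\chi'=\chi\}.
\end{equation}
For fixed $\lambda$, the lifts $\chi'$ form a torsor under $\Hom(L,\langle\tau\rangle)$. Thus $\tilde r$ is finite \'etale, and both $s$ and $r$ are smooth of relative dimension one.

\begin{proposition}\label{prop:step}
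Let $k$ be a field and let $z\in Z_{\ell,\rho}(k)$. Let $S'$ and $S$ be the surfaces over $k$ given by $s(z)$ and $r(z)$. Then there is a dominant rational map $S'\dashrightarrow S$ over $k$ of degree $\ell^2$.
\end{proposition}

\begin{proof}
Write $z=(E',\chi',\tau)$, and let $X$ be the blow-up of $S'$ at $\tau$, with exceptional curve $\Theta$. We identify $E'$ with its strict transform, a member of $|-K_X|$. Its normal bundle $N=\cO_{E'}(o-\tau)$ has order $\ell$. The sequences
\[
0\to\cO_X((i-1)E')\to\cO_X(iE')\to N^{\otimes i}\to0
\]
show that $h^0(iE')=1$ for $0\leq i<\ell$, and that $|\ell E'|$ is a pencil without base points. It defines a relatively minimal genus one fibration $X\to\PP^1$. Let $J\to\PP^1$ be its relatively minimal Jacobian fibration. The curve $\Theta$ has degree $\ell$ on the generic fibre $X_\eta$, so $x\mapsto\cO(\ell x-\Theta)$ is a dominant map $X\dashrightarrow J$ of degree $\ell^2$ over $k$. In particular $J$ is geometrically rational.

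It remains to identify $J$ with the blow-up of $S$ at its base point. We work over $\bar k$, noting that all identifications below are Galois equivariant.

We have $K_X^\perp=L\oplus\ZZ K_X$. A component of a reducible fibre of $X$ would be a $(-2)$-curve disjoint from $E'$. Its class would be $\alpha+nK_X$ for a root $\alpha$, and restriction to $E'$ would give $\chi'(\alpha)\in\langle\tau\rangle$, which is excluded. There is no multiple fibre besides $\ell E'$, because $K_X$ is primitive and $h^0(iE')=1$ for $i<\ell$. So the vertical classes are the multiples of $K_X$, and by Tsen's theorem
\[
J(\bar k(\PP^1))=\Pic^0(X_\eta)=K_X^\perp/\ZZ K_X=L .
\]
By the Shioda--Tate formula, all fibres of $J$ are irreducible. Contracting the zero section gives a del Pezzo surface $S''$ of degree one, with a group isomorphism $\mu\colon L\to K_{S''}^\perp$.

Next consider the point $0\in\PP^1$ below $\ell E'$. After adjoining an $\ell$-th root of a local parameter at $0$ and normalizing, $X$ becomes a smooth family. Its special fibre $\widetilde E$ is the connected \'etale $\mu_\ell$-cover of $E'$ defined by $N$. The group $\mu_\ell$ acts on $\widetilde E$ by translations, hence trivially on $\Pic^0(\widetilde E)$. Therefore $J$ has good reduction at $0$, with fibre $\Pic^0(\widetilde E)$, and the section $\mu(\alpha)$ specializes to the pullback of $\chi'(\alpha)$. The pullback map $\Pic^0(E')\to\Pic^0(\widetilde E)$ has kernel $\langle N\rangle=\langle\tau\rangle$. So the fibre is $E'/\langle\tau\rangle$, and $\mu(\alpha)$ specializes to $\varphi\chi'(\alpha)$.

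We claim that $\mu$ is an isometry. Let $\alpha$ be a root and let $D=\alpha+nK_X$. Neither $D$ nor $K_X-D$ is effective, since an effective divisor in $K_X^\perp$ is vertical. Riemann--Roch then shows that $\cO_X(D)$ has no cohomology. Taking $n=0$ and $n=\ell$, we find that $\alpha$ restricts non-trivially to every reduced fibre of $X$. Since also $\varphi\chi'(\alpha)\neq0$, the section $\mu(\alpha)$ is disjoint from the zero section. Hence $\mu$ maps the $240$ roots bijectively to the $240$ roots. The product of two non-proportional roots is determined by whether their sum or their difference is a root, so the claim follows.

Thus $\mu$ is a marking, and $S''$ has an anticanonical curve with period $\tilde r(z)$. By Lemma~\ref{lem:torelli}, the surfaces $S''$ and $S$ define the same point of $M_\rho(k)$. They are therefore isomorphic over $k$.
\end{proof}

\section{The fibres of the correspondences}\label{sec:fibres}

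In this section we work over an algebraically closed field $\Omega$. The results apply equally to all twists.

\subsection{Irreducibility}
We say that a pair $(S,\ell)$ is \emph{admissible} if $\ell=2$, or if $\ell\geq13$ and $S$ is not isotrivial. Let $\mathcal E$ be the generic anticanonical curve of $S$, an elliptic curve over $F=\Omega(\PP^1)$. Let $G\subset\SL_2(\FF_\ell)$ be the Galois group of $F(\mathcal E[\ell])/F$.

\begin{lemma}\label{lem:monodromy}
If $(S,\ell)$ is admissible, then $G$ is transitive on $\mathcal E[\ell]\setminus\{0\}$, and $\rH^1(G,\mathcal E[\ell])=0$.
\end{lemma}

\begin{proof}
Suppose that $\ell=2$. As $\mathcal E(F)$ is torsion-free, $G\subset\mathfrak S_3$ fixes no non-zero vector, so it contains $\ZZ/3$.

Suppose that $\ell\geq13$. The map $j\colon\PP^1\to\PP^1$ is non-constant of degree at most $12$. It has a pole of order prime to $\ell$, so $\ell$ divides $|G|$ by the theory of the Tate curve. Then $G$ is either $\SL_2(\FF_\ell)$ or contained in a Borel subgroup \cite[Proposition 15]{Ser}. In the second case $j$ factors through $X_0(\ell)$ and has degree at least $\ell+1$, which is impossible.

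In both cases $G$ is transitive. It also has a normal subgroup of order prime to $\ell$ without non-zero invariants, namely $\ZZ/3$ or $\{\pm1\}$. The inflation-restriction sequence gives the vanishing.
\end{proof}

\begin{proposition}\label{prop:irreducible}
If $(S,\ell)$ is admissible, then $s^{-1}(S)$ and $r^{-1}(S)$ are non-empty irreducible curves in $Z_\ell$.
\end{proposition}

\begin{proof}
The curve $s^{-1}(S)$ is open in the curve of points of order $\ell$ on the anticanonical curves of $S$. The latter is irreducible by Lemma~\ref{lem:monodromy}. The open subset is non-empty because roots have infinite order in $\mathcal E(F)$.

The curve $r^{-1}(S)$ is finite \'etale over $\pi^{-1}(S)$. We must show that $\Gal(\bar F/F)$ is transitive on the set \eqref{eq:fibre} for the generic period $\chi\colon L\xrightarrow{\sim}\mathcal E(F)$. It is transitive on the choices of $\lambda$, by Lemma~\ref{lem:monodromy} and the Weil pairing.

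Fix $\lambda$, and let $\Gamma=\Gal(\bar F/F(\mathcal E[\ell]))$. For $\alpha\in L$, let $c_\alpha\colon\Gamma\to\mathcal E[\ell]$ be the Kummer homomorphism of $\chi(\alpha)$. An element $\sigma\in\Gamma$ translates the lifts $\chi'$ by the homomorphism
\[
\alpha\mapsto\lambda(c_\alpha(\sigma))\,\tau .
\]
These translations exhaust $\Hom(L,\langle\tau\rangle)$ as soon as $\lambda\circ c_\alpha\neq0$ for all $\alpha\notin\ell L$. For such $\alpha$, the Kummer class in $\rH^1(F,\mathcal E[\ell])$ is non-zero. Its restriction $c_\alpha$ is non-zero because $\rH^1(G,\mathcal E[\ell])=0$. The image of $c_\alpha$ is $G$-stable, so it is all of $\mathcal E[\ell]$, and $\lambda\circ c_\alpha\neq0$.
\end{proof}

A smooth morphism with irreducible fibres over an irreducible base has irreducible source. Hence $s^{-1}(D)$ and $r^{-1}(D)$ are irreducible of dimension $\dim D+1$ whenever $D\subset M'$ is an irreducible subvariety and $\ell\geq13$. In particular $Z_\ell$ is irreducible.

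\subsection{Avoiding a closed subset}
The next lemma allows degenerate $\chi$. This will let us treat the boundary of $M$ together with its interior.

\begin{lemma}\label{lem:avoid}
Let $B\subsetneq M$ be closed. There is an integer $\ell(B)\geq13$ with the following property. For every isogeny of elliptic curves $\varphi\colon E'\to E$ of prime degree $\ell\geq\ell(B)$, every homomorphism $\chi\colon L\to E$ has a non-degenerate lift $\chi'\colon L\to E'$ with $\pi(E',\chi')\notin B$.
\end{lemma}

\begin{proof}
Call $\chi'\in\Hom(L,E')\simeq(E')^8$ \emph{bad} if it is degenerate or if $\pi(E',\chi')\in B$. The pencil of cubics through eight general points has only nodal singular members, so it contains a smooth member with any prescribed $j$-invariant. Hence, for every $E'$, the bad locus is a proper closed subset of $(E')^8$.

Let $E'$ vary in the Weierstrass family $y^2=x^3+ax+b$. The bad loci are the fibres of a closed subset of the product of $(\PP^2)^8$ with the affine base of this family. So there is an integer $e$, independent of $E'$, such that the bad locus lies in the zero set of a form of degree at most $e$ in each factor which does not vanish identically on $(E')^8$.

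Such a form vanishes identically on $\{x\}\times(E')^7$ for at most $3e$ points $x$. By induction on the number of factors, it has at most $24e\ell^7$ zeros on a product of eight subsets of cardinality $\ell$. The $\ell^8$ lifts of $\chi$ form such a product. So any $\ell>24e$ works.
\end{proof}

\section{The main construction}\label{sec:main}

\begin{construction}\label{con:chains}
Let $k$ be a field, let $x'\in M'_\rho(k)$, and let $\ell_1,\ell_2,\dots$ be primes which are at least $13$. Put $Y_0=\Spec k$, and let $f_0\colon Y_0\to M'_\rho$ be the point $x'$. Define inductively
\[
Y_{i+1}=\{(y,z)\in Y_i\times Z_{\ell_{i+1},\rho} : f_i(y)=s(z),\ r(z)\in M'_\rho\},\qquad f_{i+1}(y,z)=r(z).
\]
The open condition $r(z)\in M'_\rho$ holds at the general point of each fibre of $s$ over $M'_\rho$. Indeed, $j(E')$ is non-constant on such a fibre, and hence so is $j(E'/\langle\tau\rangle)$. By Proposition~\ref{prop:irreducible}, $Y_i$ is smooth and geometrically irreducible of dimension $i$. By Proposition~\ref{prop:step}, the surface $x'$ dominates the surface $f_i(y)$ over $k$ for every $y\in Y_i(k)$.
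\end{construction}

The next two subsections concern geometric properties. There we extend scalars to $\bar k$ and drop $\rho$.

\subsection{Dominance}

\begin{lemma}\label{lem:dominant}
The primes $\ell_1,\dots,\ell_8$ can be chosen so that $f_8$ is dominant.
\end{lemma}

\begin{proof}
Let $D_i$ be the closure of $f_i(Y_i)$ in $M$. Suppose that $\dim D_i=i<8$, and take $\ell_{i+1}\geq\ell(D_i)$. The variety $H=s^{-1}(D_i\cap M')$ is irreducible of dimension $i+1$, and $r(H)$ is dense in $D_{i+1}$. The fibres of $r$ are curves, so $\dim D_{i+1}$ is $i$ or $i+1$.

Suppose that it is $i$. Then $H'=r^{-1}(D_{i+1}\cap M')$ is irreducible of dimension $i+1$, and it contains a dense open subset of $H$. So $H\cap H'$ is dense in $H'$, and $s(H')\subset D_i$. But $H'$ contains entire fibres \eqref{eq:fibre} of $\tilde r$, which contradicts Lemma~\ref{lem:avoid}. Hence $\dim D_{i+1}=i+1$.
\end{proof}

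\subsection{Connectedness of the general fibre}
The space $M$ is far from simply connected. We therefore compare it with a larger configuration space.

\begin{lemma}\label{lem:simplyconnected}
Let $\widetilde P$ be the variety of tuples $(C,p_1,\dots,p_8)$, where $C$ is a smooth plane cubic and the $p_i\in C$ are distinct. The projection $\widetilde P\to(\PP^2)^8$ is smooth, and its image $Q$ is simply connected.
\end{lemma}

\begin{proof}
Eight distinct points on a smooth cubic $C$ impose independent conditions on cubics, since $\cO_C(3)(-\sum p_i)$ has degree one. So $Q$ is open, and $\widetilde P$ is open in a $\PP^1$-bundle over $Q$. By purity of the branch locus, it suffices to show that the complement of $Q$ contains no divisor.

The locus where two points coincide has codimension two. Let $I$ be the variety of tuples $(C,p_1,\dots,p_8)$ with $C$ a singular cubic and $p_i\in C$. The singular cubics form an irreducible hypersurface in $\PP^9$ whose general member is irreducible. So $I$ has exactly one component of dimension $16$, and any other component is smaller. That component dominates $(\PP^2)^8$, because every pencil has a singular member. Suppose that all cubics through the points of some divisor of $(\PP^2)^8$ were singular. The preimage of this divisor in $I$ would then have dimension at least $16$, a contradiction.
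\end{proof}

\begin{proposition}\label{prop:connected}
If $f_8$ is dominant and $\ell_9$ is large enough, then $f_9\colon Y_9\to M$ is dominant with geometrically irreducible generic fibre.
\end{proposition}

\begin{proof}
The extension $\bar k(Y_8)/\bar k(M)$ is finite. Choose a closed subset $B\subsetneq M$ such that the normalization of $M$ in $\bar k(Y_8)$ is \'etale over $M\setminus B$. Take $\ell=\ell_9\geq\ell(B)$, and write $Z=Z_\ell$. Then $Y_9$ dominates $Z$, so $f_9$ is dominant, and
\[
\bar k(Y_9)=\bar k(Y_8)\otimes_{\bar k(M),s}\bar k(Z).
\]
Now embed $\bar k(M)$ in $\bar k(Y_9)$ by means of $f_9$, and let $F$ be its algebraic closure there. We have to show that $F=\bar k(M)$. The generic fibre of $r$ is geometrically integral by Proposition~\ref{prop:irreducible}. Hence $F\otimes_{\bar k(M),r}\bar k(Z)$ is a field, and there is an inclusion of extensions of $\bar k(Z)$
\begin{equation}\label{eq:inclusion}
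F\otimes_{\bar k(M),r}\bar k(Z)\ \subset\ \bar k(Y_8)\otimes_{\bar k(M),s}\bar k(Z).
\end{equation}

A point of $\widetilde P$ defines an elliptic curve $E=\Pic^0(C)$ and a possibly degenerate homomorphism $\chi\colon L\to E$. Let $\widetilde Z\to\widetilde P$ be the finite \'etale cover parametrizing the pairs $(\lambda,\chi')$ of \eqref{eq:fibre}. The part of $\widetilde Z$ over $U\subset Q$ is dense and equals $Z\times_{r,M}U$. In particular $\widetilde Z$ is irreducible.

Let $\widetilde V\subset\widetilde Z$ be the open set on which $\chi'$ is non-degenerate and $\pi(E',\chi')\notin B$. The map $s$ extends to a morphism $\widetilde V\to M\setminus B$. By \eqref{eq:inclusion} and the choice of $B$, the normalization of $\widetilde V$ in $F\otimes_{\bar k(M),r}\bar k(\widetilde Z)$ is \'etale over $\widetilde V$.

Let $Q_F$ be the normalization of $Q$ in the field $F\otimes_{\bar k(M)}\bar k(U)$. The morphism $\widetilde V\to Q$ is smooth, and it is surjective by Lemma~\ref{lem:avoid}. Normalization commutes with smooth base change, so $Q_F\times_Q\widetilde V$ is the \'etale cover of the previous paragraph. By descent, $Q_F\to Q$ is \'etale. It has degree one by Lemma~\ref{lem:simplyconnected}, so $F=\bar k(M)$.
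\end{proof}

\subsection{Joining two surfaces}
We prove Theorem~\ref{thm:A} in a form that allows lifting. It is the case $R=k$ of the following statement.

\begin{theorem}\label{thm:main}
Let $R$ be a henselian valuation ring, possibly a field, whose residue field $k$ is PAC of characteristic zero. Let $K$ be its fraction field. Let $S$ and $S'$ be smooth projective $R$-schemes whose fibres are del Pezzo surfaces of degree one, and assume that the special fibres have the same type. Then there is a dominant rational map $S'_K\dashrightarrow S_K$ over $K$.
\end{theorem}

\begin{proof}
Since $\pi_1(\Spec R)=\Gal(\bar k/k)$, the two surfaces give points $x,x'\in M_\rho(R)$ for the same $\rho$. We denote their reductions by $x_0$ and $x_0'$. As $r$ is smooth, every $k$-point of $r^{-1}(x_0)$ lifts to an $R$-point of $r^{-1}(x)$. The same holds for $s$ and $x'$.

We first reduce to the case where $x_0,x_0'\in M'_\rho(k)$. Suppose that $x_0'$ is isotrivial. For $\ell=2$, the curve $s^{-1}(x_0')$ has a $k$-point by Proposition~\ref{prop:irreducible}. Lift it to an $R$-point $z$ with $s(z)=x'$. An elliptic curve which is $2$-isogenous to one with $j=0$ has $j=54000$. So the reduction of $r(z)$ is not isotrivial, and by Proposition~\ref{prop:step} we may replace $x'$ by $r(z)$. If $x_0$ is isotrivial, we argue in the same way with $r$ and $s$ exchanged.

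Apply Construction~\ref{con:chains} to $x_0'$, with primes as in Lemma~\ref{lem:dominant} and Proposition~\ref{prop:connected}. By generic smoothness and constructibility, there is a dense open set $V\subset M_{\rho,k}$ over which $f_9$ is smooth with non-empty geometrically irreducible fibres.

Let $B$ be the complement of $V$, and take a prime $\ell\geq\ell(B)$. The curve $r^{-1}(x_0)\subset Z_{\ell,\rho}$ is geometrically integral, and it meets $s^{-1}(V)$ by Lemma~\ref{lem:avoid}. Choose a $k$-point in the intersection and lift it to an $R$-point $z$ with $r(z)=x$. The surface $s(z)$ dominates $x$ over $K$. We may therefore assume that $x_0\in V(k)$.

Now $f_9^{-1}(x_0)$ is geometrically integral, so it has a $k$-point $y_0$. Construction~\ref{con:chains}, carried out over $R$ for $x'$ with the same primes, gives a smooth $R$-scheme $\mathcal Y_9$ with special fibre $Y_9$ and a morphism $\mathcal Y_9\to M_\rho$. This morphism is smooth at $y_0$, because its special fibre is. By Hensel's lemma, $y_0$ lifts to an $R$-point of $\mathcal Y_9$ above $x$. Nine applications of Proposition~\ref{prop:step} over $K$ complete the proof.
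\end{proof}

\section{Applications to finite and local fields}\label{sec:applications}

\subsection{Dominant maps of bounded degree}

\begin{theorem}\label{thm:local}
There are constants $p_0$ and $d$ for which the statement of Theorem~\ref{thm:B} holds.
\end{theorem}

\begin{proof}
We treat local fields. For finite fields the argument is the same, with the trivial valuation. For $p\geq5$, a surface with good reduction has a smooth model
\[
y^2=x^3+a_4(u,v)x+a_6(u,v)
\]
in $\PP(1,1,2,3)$ over the ring of integers. By B\'ezout's theorem, it is enough to bound the degrees of the polynomials which define a separable dominant map between two such surfaces.

Suppose that no bound exists. Then for each $n\geq5$ there are a local field $K_n$ of residue characteristic at least $n$, and surfaces $S_n,S_n'$ over $K_n$ with good reduction and of the same type, such that no separable dominant map $S_n'\dashrightarrow S_n$ is given by polynomials of degree at most $n$. Passing to a subsequence, we may assume that the type $w$ is independent of $n$.

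Let $R$ be a non-principal ultraproduct of the rings of integers of the $K_n$. It is a henselian valuation ring. Its residue field is an ultraproduct of finite fields and has characteristic zero, so it is PAC by \cite{Ax}. The equations of $S_n$ and $S_n'$ define del Pezzo surfaces $S$ and $S'$ over $R$. Their special fibres have the same type. Indeed, all $240$ exceptional curves are defined over the ultraproduct of the residue field extensions of degree $\operatorname{ord}(w)$, and the ultraproduct of the Frobenius elements permutes them as $w$ does.

By Theorem~\ref{thm:main}, there is a dominant map $S'\dashrightarrow S$ over the fraction field of $R$. It is given by polynomials of some degree $e$. The existence of polynomials of degree at most $e$ defining a rational map with non-zero Jacobian determinant is a first-order condition on the coefficients of the two equations. By \L o\'s's theorem it holds for infinitely many $n$, a contradiction.
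\end{proof}

\subsection{Unirationality over \texorpdfstring{$p$}{p}-adic fields}
Let $K$ be a finite extension of $\QQ_p$. We use three known results about smooth projective geometrically rational surfaces over $K$.
\begin{enumerate}[label=(\alph*)]
\item Such a surface has a birational morphism over $K$ onto a del Pezzo surface or onto a conic bundle over a curve of genus zero \cite{Isk}.
\item A conic bundle over $\PP^1_K$ with a $K$-point is unirational \cite{Yan}. So is a del Pezzo surface of degree at least two with a $K$-point, by \cite{Man,STV}, since its $K$-points are then Zariski dense.
\item A del Pezzo surface of degree one and Picard rank greater than one is unirational \cite{KM}.
\end{enumerate}

The next proposition uses twists without multiple fibres. As in \cite{CLOP}, the point is to dominate $S$ by a surface whose minimal model is easier to handle.

\begin{proposition}\label{prop:brauer}
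Let $S$ be a del Pezzo surface of degree one over $K$ with good reduction. If $\rH^1(K,L)\neq0$, then $S$ is unirational over $K$.
\end{proposition}

\begin{proof}
Let $J\to\PP^1$ be the blow-up of $S$ at its base point. The group $L$ acts on $J_{\bar K}$ by translations. Let $X\to\PP^1$ be the twist of $J$ by a non-zero class $\xi\in\rH^1(K,L)$, of order $n$. The generic fibre of $X$ is a torsor killed by $n$, so multiplication by $n$ descends to a dominant map $X\dashrightarrow J$. The sections of $X_{\bar K}$ form an $L$-torsor of class $\xi$, so $X$ has no section over $K$.

We check that $X(K)\neq\emptyset$. Let $K'/K$ be the splitting field of $L$, which is unramified. As $L$ is torsion-free, $\xi$ comes from $\rH^1(\Gal(K'/K),L)$. Choose $b\in\PP^1(K)=\PP^1(\cO_K)$ with $J_b$ smooth. Let $\mathcal G$ be the smooth locus of the corresponding anticanonical curve on a smooth model of $S$. It is a smooth group scheme over $\cO_K$ with connected fibres, and restriction to $J_b$ maps $L$ into $\mathcal G(\cO_{K'})$. By Lang's theorem and Hensel's lemma,
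\[
\rH^1(\Gal(K'/K),\mathcal G(\cO_{K'}))=0.
\]
Hence the torsor $X_b$ is trivial.

Now apply (a) to $X$, which has $K_X^2=0$. A birational morphism onto a del Pezzo surface of degree one would contract a single $(-1)$-curve, defined over $K$. Since $-K_X$ is the class of a fibre, that curve would be a section, and there is none. So $X$ is birational to a conic bundle over $\PP^1_K$ or to a del Pezzo surface of degree at least two, with a $K$-point. It is unirational by (b), and hence so is $S$.
\end{proof}

\begin{theorem}\label{thm:unirational}
Both assertions of Theorem~\ref{thm:C} hold.
\end{theorem}

\begin{proof}
Since $w$ has finite order, $\det(1-w)$ is a non-negative integer. If it is $0$, then the Picard rank is greater than one and (c) applies. Otherwise $\rH^1(K,L)=L/(1-w)L$ has order $\det(1-w)$, so Proposition~\ref{prop:brauer} applies unless this number is $1$. This proves (i). For (ii), suppose that one surface of type $w$ with good reduction is unirational. By Theorem~\ref{thm:local} it dominates all the others, so they are unirational too.
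\end{proof}

\end{document}
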